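\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{tikz}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\B{\mathcal{B}}
\def\e{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}

\title{Mixing of the random Ehrenfest wind-tree model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the wind-tree model whose trees are parallel squares with Poisson distributed centers and independent sizes. The law of the sizes is smooth, and may be arbitrarily concentrated. At any fixed subcritical density, and in every direction not parallel to a side, we show that the flow seen from the particle has absolutely continuous spectrum, and so is mixing. We also show that the directions of $K$ particles launched in the same forest become independent and uniformly distributed as time tends to infinity. For this model this answers the question of the Ehrenfests, with no averaging over time. Mixing also holds, in almost every direction, for a random forest of disjoint trees.
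\end{abstract}
\maketitle

\section{Introduction}

The wind-tree model goes back to the survey of 1912 in which Paul and Tatiana Ehrenfest examined Boltzmann's account of the approach to equilibrium \cite{EhEh}. Parallel squares, the trees, are scattered irregularly over the plane. Point particles, the wind, fly among them with elastic reflections and do not see each other. A particle only ever takes four directions. Assuming molecular chaos, the Ehrenfests showed that a wind which initially blows in one direction ends up divided equally among the four. The problem is to derive this from the dynamics.

M\'alaga Sabogal and Troubetzkoy \cite{MSTr3} put the question for $K$ particles: does the number moving in each direction become close to $K/4$? They proved that for a Baire generic configuration and almost every direction the flow has infinite ergodic index. As they point out, the number of particles in a given direction is not an integrable function on the infinite table. Their theorem therefore gives equalization only for time averages of localized or weighted counts. It also says nothing about a configuration chosen at random.

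Here we treat a random forest of fixed density, and we count all the particles at a single time $t$. The trees have Poisson distributed centers and random sizes. We show that the flow seen from the particle has absolutely continuous spectrum, and that the directions of $K$ particles in the same forest converge in law to $K$ independent uniform directions. Both results hold in every direction not parallel to a side, including the diagonal one used by the Ehrenfests. We know of no earlier proof of mixing for a wind-tree model. For a periodic forest the flow seen from the particle lives on a compact translation surface, so by a theorem of Katok it is never mixing \cite{Ka}.

The sizes of our trees may be as close to each other as one likes, but their law must have a smooth density. Our proof does not reach trees of exactly equal size. Nor do we decide whether the flow on the infinite table is ergodic.

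The main observation is that dilating the forest by $1+\e$ only rescales time. An orbit of length $t$ sees $O(t)$ trees, and cannot detect the dilation when $\e\ll t^{-1/2}$. So correlations vary slowly, and their second derivatives are square integrable. As in the work of Forni and Ulcigrai \cite{FoUl}, this gives absolute continuity away from the frequency zero. Ergodicity of the flow seen from the particle takes care of that frequency, and recurrence lets us pass from one particle to many. We prove these two auxiliary facts using dead-end corridors of the forest, which act on the orbits as independent random rotations. Our criterion for ergodicity is a version, for families of interval exchanges, of the energy argument by which OpenAI, building on work of Forni and Moll, proved that irrational triangular billiards are ergodic \cite{OA}. In particular the regularization of invariant functions is of the same kind as there.

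Random wind-tree models have mostly been studied in the limit of low density. Gallavotti derived the linear Boltzmann equation \cite{Ga}, and Lutsko and T\'oth proved an invariance principle in dimension three \cite{LuTo}; like them, we reveal the forest along the orbit. The importance of retracing orbits when trees overlap was noticed by Hauge and Cohen \cite{HaCo}. For other Baire generic results see \cite{MSTr1,MSTr2}, and for periodic forests see \cite{AvHu,DeHuLe,FrUl,LuMa}.

\section{Definitions and main results}

We use coordinates in which the sides of the trees are horizontal and vertical, and write $Q_R=[-R,R]^2$. Fix a nonzero function $p\ge0$ of class $C^2$ with compact support in $(0,\infty)$. The \emph{tree} $(z,a)$ is the closed square with center $z$ and side $a$. The \emph{forest} $\omega$ is a Poisson process of trees with intensity $dz\,p(a)\,da$, and $\P$ is its law. Thus $\int p$ is the density of the forest, and the sizes are independent with density proportional to $p$.

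Trees may overlap. A \emph{cluster} is a connected component of their union, and the \emph{table} is the closure of the complement of this union. We assume that the density is subcritical:
\begin{itemize}
\item[(H)] almost surely every cluster is bounded and the table has an unbounded component.
\end{itemize}
This holds when $\int p$ is small compared with the inverse square of the largest size \cite{MeRo}. Each boundary curve of the table lies in a cluster, and so is closed. Hence the unbounded component is unique. We call it $\B^\omega$.

Fix $\theta\in(0,\pi/2)$, and let $[\theta]$ be the set of the four directions $(\pm\cos\theta,\pm\sin\theta)$. The Ehrenfests took $\theta=\pi/4$. Almost surely the corners of the table have angle $\pi/2$ or $3\pi/2$. An orbit which hits a corner of the first kind is reversed. The corners of the second kind are \emph{singular}, and an orbit which hits one stops. With the usual gluings along the sides, $X^\omega=\B^\omega\times[\theta]$ is a connected translation surface of infinite area. The billiard flow $\phi_t$ is a straight line flow on it, and preserves the area $d\zeta$.

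A particle in the state $\zeta=(z,v)$ sees $\omega_\zeta=(\omega-z,v)$. Let $\Omega$ be the set of pairs $(\omega,v)$ for which the origin is in the table, and $\Omega_\infty$ the subset for which it is in $\B^\omega$. The \emph{flow seen from the particle} is defined on $\Omega$ by
$$\Phi_t(\omega_\zeta)=\omega_{\phi_t\zeta}.$$
By stationarity it preserves the product of $\P$ with the counting measure on $[\theta]$. We call this measure $m$, normalized so that $m(\Omega_\infty)=1$. For a real function $f\in L^2(\Omega)$, the \emph{spectral measure} $\sigma_f$ is defined by $\hat\sigma_f(t)=\int f\cdot f\circ\Phi_t\,dm$.

\begin{theorem}\label{main}
Assume \emph{(H)} and let $\theta\in(0,\pi/2)$. Every $f\in L^2(\Omega_\infty)$ of mean zero has an absolutely continuous spectral measure. In particular $\Phi_t$ is mixing on $(\Omega_\infty,m)$.
\end{theorem}

Theorem \ref{main} averages over the forest. The next result concerns a cloud of particles in one forest. It is a form of global-local mixing in the sense of Lenci \cite{Le}; see \cite{DoNa} for hyperbolic examples.

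\begin{theorem}\label{cloud}
Assume \emph{(H)} and let $\theta\in(0,\pi/2)$. Let $f\in L^\infty(\Omega_\infty)$ be real with mean zero. For $\rho\in L^1(\R^2\times[\theta])$ put
$$F_t(\omega)=\int_{X^\omega}\rho(\zeta)\,f(\Phi_t\omega_\zeta)\,d\zeta .$$
Then
\begin{enumerate}
\item $F_t\to0$ in $L^2(\P)$ as $t\to\infty$;
\item for almost every $\omega$ and every $\rho$, $\ \frac1S\int_0^SF_t(\omega)^2\,dt\to0$ as $S\to\infty$.
\end{enumerate}
\end{theorem}

To get a forest of disjoint trees, delete from $\omega$ every tree which meets another one. We call the result the \emph{thinned forest}. Its table is connected, and we define $\Phi_t$ and $m$ from this table as before.

\begin{theorem}\label{disjoint}
For every $p$ and almost every $\theta$, the conclusion of Theorem \ref{main} holds for the thinned forest.
\end{theorem}

\subsection{The question of the Ehrenfests}
The Ehrenfests counted particles per unit area. Fill $\B^\omega$ uniformly with wind of direction $\theta$, and let $i\in[\theta]$. Among the particles which start in $Q_R$, consider the proportion which have direction $i$ at time $t$. By the ergodic theorem for translations, as $R\to\infty$ it converges almost surely to
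$$w_i(t)=4\,m\{(\omega,v)\in\Omega_\infty: v(0)=\theta,\ v(t)=i\}.$$
Mixing gives their prediction.

\begin{corollary}
In the setting of Theorem \ref{main} or of Theorem \ref{disjoint}, $w_i(t)\to1/4$ as $t\to\infty$ for each $i\in[\theta]$.
\end{corollary}

Now we turn to the formulation of \cite{MSTr3}. Launch $K$ particles in the direction $\theta$. Suppose that their initial positions are independent of the forest and have a joint density on $\R^{2K}$. Let $v_k(t)$ be the direction of the $k$th particle, and $E$ the event that all the particles start in $\B^\omega$.

\begin{corollary}
Assume \emph{(H)} and let $\theta\in(0,\pi/2)$. For all $i_1,\dots,i_K\in[\theta]$,
$$\mathrm{Prob}\big(E,\ v_1(t)=i_1,\dots,v_K(t)=i_K\mid\omega\big)\longrightarrow 4^{-K}\,\mathrm{Prob}(E\mid\omega)$$
in probability as $t\to\infty$. Thus, given $E$, the numbers of particles in the four directions converge in law to the multinomial distribution with parameters $K$ and $(\frac14,\frac14,\frac14,\frac14)$.
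\end{corollary}

\begin{proof}
For a product density the left side is a product of $K$ integrals. Apply Theorem \ref{cloud}(1) to the $k$th one with $f=1_{\{v=i_k\}}-\frac14$. Linear combinations of product densities are dense in $L^1(\R^{2K})$, which gives the general case.
\end{proof}

So at any large time each of the four numbers is $K/4$, up to the usual fluctuations of order $\sqrt K$.

\section{Proof of wind-tree results}

The letter $C$ denotes constants which may change from line to line. We use the Mecke formula, Palm measures and the mass transport principle as in \cite{LaPe}.

\subsection{Dilations}\label{sdil}
Let $D_\e$ multiply all centers and sizes by $e^\e$. Then
\begin{equation}\label{scale}
\Phi_{e^\e t}\circ D_\e=D_\e\circ\Phi_t .
\end{equation}
The forest $D_\e\omega$ is Poisson, with $p$ replaced by $p_\e(a)=e^{-3\e}p(e^{-\e}a)$. We write $\E_\e$ for the corresponding expectation, and always take $|\e|<1$.

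A \emph{cell} is a square of the unit grid, and to examine it means to look at the trees centered in it. A function of the forest is \emph{computable from $N$ cells} if its value is found by examining at most $N$ cells in succession. Each cell may be chosen according to what has been seen so far.

\begin{lemma}\label{score}
Let $|\Psi|\le1$ be computable from $N\ge1$ cells. Then $\e\mapsto\E_\e\Psi$ is of class $C^2$, and its $k$th derivative is at most $CN^{k/2}$ in absolute value, for $k=1,2$.
\end{lemma}

\begin{proof}
By examining extra cells we may assume that exactly $N$ distinct cells are seen. Their contents, listed in order and translated to the origin, are independent and identically distributed. Hence $\E_\e\Psi=\int\tilde\Psi L_\e$, where $|\tilde\Psi|\le1$ does not depend on $\e$, and
$$L_\e=e^{-N\int p_\e}\prod_ip_\e(a_i)$$
is the density of the Poisson process in $N$ cells with respect to a fixed measure on finite configurations. The map $\e\mapsto L_\e$ is $C^2$ with values in $L^1$. Denote derivatives in $\e$ by dots, and put
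$$J_1=\sum_i\frac{\dot p_\e}{p_\e}(a_i)-N\!\int\dot p_\e,\qquad J_2=\sum_i\frac{\ddot p_\e}{p_\e}(a_i)-N\!\int\ddot p_\e .$$
Both $\dot p_\e$ and $\ddot p_\e$ vanish almost everywhere on the zero set of $p_\e$. So almost everywhere
$$\dot L_\e=J_1L_\e,\qquad \ddot L_\e=\Big(J_1^2-\sum_i\Big(\frac{\dot p_\e}{p_\e}\Big)^2(a_i)+J_2\Big)L_\e .$$
A nonnegative $C^2$ function satisfies $p'^2\le2\|p''\|_\infty\,p$. Therefore $I=\int\dot p_\e^2/p_\e$ is bounded. The expectations of $J_1^2$ and of $\sum_i(\dot p_\e/p_\e)^2(a_i)$ both equal $NI$, and $\E_\e|J_2|\le2N\int|\ddot p_\e|$. The lemma follows.
\end{proof}

We extend functions on $\Omega$ or $\Omega_\infty$ by zero. Call $f$ \emph{regular} if it depends only on $v$ and on the trees centered in a bounded set, and if $\e\mapsto f\circ D_\e$ is $C^2$, with $f\circ D_\e$ and its two derivatives uniformly bounded.

Regular functions are dense in $L^2(\Omega)$. Indeed, let $f_0$ be the product of $1_\Omega$ with a bounded continuous function of $v$ and of finitely many sums $\sum_{(z,a)\in\omega}\psi(z,a)$, where the $\psi$ are continuous with compact support. Such $f_0$ are dense, and $f_0\circ D_\e$ is continuous in $\e$. Averaging $f_0\circ D_\e$ against a smooth approximate identity in $\e$ gives regular functions which converge to $f_0$.

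\begin{proposition}\label{slow}
Let $f\in L^2(\Omega)$ be real and let $\rho\in L^1(\R^2\times[\theta])$.
\begin{enumerate}
\item The measure $\sigma_f$ is absolutely continuous on $\R\setminus\{0\}$.
\item Let $F_t=\int\rho(\zeta)f(\Phi_t\omega_\zeta)\,d\zeta$. For each $S>0$,
$$\sup_{0\le s\le S}\big|\E F_{t+s}^2-\E F_t^2\big|\to0\qquad\text{as }t\to\infty.$$
\end{enumerate}
\end{proposition}

\begin{proof}
The functions satisfying (1) form a closed subspace. By Minkowski's inequality $\|F_t\|_{L^2(\P)}\le C\|\rho\|_1\|f\|_2$ for all $t$. So we may assume that $f$ is regular and that $\rho$ is smooth with compact support. Write $f_\e=f\circ D_\e$ and let $t\ge1$.

For a given initial state $\zeta$, the function $f_\e(\Phi_t\omega_\zeta)$ and its derivatives in $\e$ are computable from $Ct$ cells. It suffices to examine, at each integer time, all the cells within a fixed distance of the particle. By \eqref{scale},
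$$\hat\sigma_f(e^\e t)=\text{const}\cdot\sum_v\E_{-\e}\big[f_\e(\omega,v)\,f_\e(\Phi_t(\omega,v))\big].$$
Differentiate at $\e=0$, using Lemma \ref{score} and the product rule. We find that $\hat\sigma_f$ is $C^2$ for $t\ge1$, with
$$|t\hat\sigma_f'(t)|\le C\sqrt t,\qquad |t^2\hat\sigma_f''(t)+t\hat\sigma_f'(t)|\le Ct .$$
Hence $|\hat\sigma_f''(t)|\le C/|t|$ for $|t|\ge1$. The distribution $\hat\sigma_f''$ is thus the sum of an $L^2$ function and a distribution of compact support. Its inverse Fourier transform, which is $-\lambda^2\,d\sigma_f(\lambda)$, is therefore a locally integrable function. This proves (1).

Put $\rho_\e(z,v)=e^{2\e}\rho(e^\e z,v)$. By \eqref{scale} again,
$$\E F_{e^\e t}^2=\iint\rho_\e(\zeta)\rho_\e(\zeta')\,\E_{-\e}\big[f_\e(\Phi_t\omega_\zeta)\,f_\e(\Phi_t\omega_{\zeta'})\big]\,d\zeta\,d\zeta' .$$
The expression in brackets is computable from $Ct$ cells. So $|\frac d{dt}\E F_t^2|\le Ct^{-1/2}$, which proves (2).
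\end{proof}

\subsection{A criterion for ergodicity}
Let $M$ be a standard measure space fibered in circles. Its points are pairs $(\xi,y)$ with $y\in\R/\ell(\xi)\Z$, and its measure is $d\mu=d\nu(\xi)\,dy$ with $\nu$ $\sigma$-finite. Let $\tau_s(\xi,y)=(\xi,y+s)$. We are given the following data.
\begin{itemize}
\item An invertible measure preserving map $T$ of $M$, and a \emph{singular set} $\Sigma$ which meets each circle in finitely many points. Outside $\Sigma$, the map $T$ is locally a translation from one circle to another.
\item A measurable function $w(\xi)>0$, and a measurable flow $g_s$ on the base which preserves $\nu$, $\ell$ and $w$.
\end{itemize}
We let $g_s$ act on $M$ by $(\xi,y)\mapsto(g_s\xi,y)$, and assume that for each $s$, almost everywhere,
\begin{equation}\label{shear}
T\circ g_s=g_s\circ T\circ\tau_{sw}.
\end{equation}

\begin{proposition}\label{crit}
Let $M'\subset M$ be a $T$-invariant union of circles of finite measure. Suppose that the number of singular points on a circle of $M'$ is $\nu$-integrable. Then every bounded $T$-invariant function $u$ which vanishes outside $M'$ is constant on almost every circle.
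\end{proposition}

\begin{proof}
On $L^2(\mu)$ let $Uf=f\circ T$ and $Y=-i\partial_y$, and define $A$ by $e^{isA}f=f\circ g_s$. The self-adjoint operators $A$, $Y$ and $w$ commute. Equation \eqref{shear} says that $Ue^{isA}U^{-1}=e^{is(A-wY)}$. With $\psi=\arctan$ it follows that $U\psi(A)=\psi(A-wY)U$.

Call $f$ \emph{admissible} if $f$ and $Uf$ are in the domain of $Y$ and $YUf=UYf$. Let $V=Y\psi(A-wY)$. For admissible $f$,
$$\langle Y\psi(A)f,f\rangle=\langle U\psi(A)f,UYf\rangle=\langle VUf,Uf\rangle .$$
The operator $V$ is symmetric, and $\|Vf\|$ and $\|VUf\|$ are at most $\frac\pi2\|Yf\|$. Subtracting $\langle Vf,f\rangle$ we get
\begin{equation}\label{comm}
\big\langle Y\big(\psi(A)-\psi(A-wY)\big)f,f\big\rangle\le\pi\,\|Yf\|\,\|Uf-f\| .
\end{equation}
Since $\psi$ is strictly increasing, the operator $W=Y(\psi(A)-\psi(A-wY))$ is nonnegative and has the same kernel as $Y$. We will find admissible $f_n\to u$ for which the right side of \eqref{comm} tends to zero. Then $\langle\min(1,W)u,u\rangle=0$, so $Yu=0$, as required.

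We work in $M'$ and assume $|u|\le1$. Let $d(\zeta)$ be the distance from $\zeta$ to $\Sigma$ along its circle. For $\delta>0$ define
$$r(\zeta)=\inf_{n\in\Z}\max\big(\delta|n|,\ d(T^n\zeta)/\delta\big).$$
This function has three properties.
\begin{itemize}
\item[(a)] $|r\circ T-r|\le\delta$. This is clear from the definition.
\item[(b)] $r$ is $\delta^{-1}$-Lipschitz on circles. Indeed, if $|s|<\delta r(\zeta)$ and $|n|<r(\zeta)/\delta$, then $T^n\tau_s\zeta=\tau_sT^n\zeta$. Hence $r(\tau_s\zeta)\ge r(\zeta)-|s|/\delta$.
\item[(c)] $\mu\{r<t\}\le(2t/\delta+1)\,\mu\{d<t\delta\}\le Ct^2$ for $t\ge\delta$.
\end{itemize}
Fix $0<\alpha<\beta$ with $\Lambda=\log(\beta/\alpha)\ge1$, and take $\delta\le\alpha/4$. Let $\chi$ equal $0$ where $r\le\alpha$, equal $1$ where $r\ge\beta$, and equal $\Lambda^{-1}\log(r/\alpha)$ in between. By (c), the integral of $r^{-2}$ over $\{\alpha/2\le r\le2\beta\}$ is at most $C\Lambda$. So (a) and (b) give
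$$\|U\chi-\chi\|\le C\delta\Lambda^{-1/2},\qquad\|Y\chi\|\le C\delta^{-1}\Lambda^{-1/2}.$$

Let $\bar u$ be the average of $u\circ\tau_s$ over $|s|\le\alpha\delta/2$. As $\delta\to0$ we have $\bar u\to u$ and
$$\|Y\bar u\|=(\alpha\delta)^{-1}\|u\circ\tau_{\alpha\delta/2}-u\circ\tau_{-\alpha\delta/2}\|=o(1/\delta).$$
Wherever $\chi$ or $U\chi$ is nonzero we have $r>\alpha/2$, so $d>\alpha\delta/2$, and so $U\bar u=\bar u$. Thus $f=\chi\bar u$ satisfies $Uf=(U\chi)\bar u$. This function vanishes near $\Sigma$, because $r\circ T\le d/\delta+\delta$. Since $T$ is a local translation elsewhere, $f$ is admissible. Finally
$$\limsup_{\delta\to0}\|Yf\|\,\|Uf-f\|\le C/\Lambda,\qquad\limsup_{\delta\to0}\|f-u\|\le C\beta .$$
Letting $\beta\to0$ and $\Lambda\to\infty$ gives the sequence $f_n$.
\end{proof}

\subsection{Slots}
After a change of unit we may assume that $p(1)>0$. Let $[a_0,b]$ contain the support of $p$, with $a_0>0$. Fix $h_0>0$ with $h_0(1+\cot\theta)<a_0/100$, and consider the five reference squares
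$$[0,1]^2,\qquad[0,1]\times[-1-h_0,-h_0],$$
$$[\tfrac45,\tfrac95]\times[-\tfrac14,\tfrac34],\qquad[\tfrac45,\tfrac95]\times[-\tfrac34,\tfrac14],\qquad[\tfrac12,\tfrac32]\times[-\tfrac12,\tfrac12].$$
A \emph{slot} is a cluster of exactly five trees which, after a translation and possibly a reflection in a vertical line, looks as follows (Figure \ref{fig}).
\begin{itemize}
\item The lower left corner of the first tree, called the \emph{anchor}, is the origin.
\item The sides of the first four trees, and the horizontal sides of the fifth, are within $h_0/10$ of those of the reference squares.
\item Let $h$ be the width of the corridor between the first two trees. The left side of the fifth tree, called the \emph{piston}, has abscissa $\frac12+\frac c2\cot\theta$ with $0\le c<2h$.
\end{itemize}
The \emph{mouth} of the slot is the segment $\{\frac14\}\times[-h,0]$.

\begin{figure}[h]
\centering
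\begin{tikzpicture}[scale=1.5]
\fill[gray!30] (0,0) rectangle (1,1);
\fill[gray!30] (0,-1.2) rectangle (1,-0.2);
\fill[gray!30] (0.8,-0.85) rectangle (1.8,0.65);
\fill[gray!30] (0.55,-0.6) rectangle (1.55,0.4);
\draw (0,0) rectangle (1,1);
\draw (0,-1.2) rectangle (1,-0.2);
\draw (0.8,-0.35) rectangle (1.8,0.65);
\draw (0.8,-0.85) rectangle (1.8,0.15);
\draw[dashed,thick] (0.55,-0.6) rectangle (1.55,0.4);
\draw[very thick,red] (0.25,-0.2)--(0.25,0);
\end{tikzpicture}
\caption{A slot, with the corridor widened. The piston is dashed and the mouth is red.}\label{fig}
\end{figure}

The piston is visible only as the end wall of the corridor, and no other tree fits into the corridor. So changing $c$ moves this wall and changes nothing else. In particular it does not change the set of slots.

From now on we consider the slots whose corridor lies in $\B^\omega$. The $j$th one has anchor $z_j$ and parameters $h_j$ and $c_j$. Let $\eta$ be the forest obtained by setting all the $c_j$ to zero. Adding a constant to one $c_j$ modulo $2h_j$ moves one center by a piecewise translation. By the Mecke formula this preserves $\P$, and it fixes $\eta$. Therefore
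\begin{equation}\label{iid}
\text{given $\eta$, the $c_j$ are independent and uniform on $\R/2h_j\Z$.}
\end{equation}

Let $\Gamma_j\subset X^\omega$ be the set of states on the $j$th mouth which head towards the piston. Give such a state the coordinate $y$ equal to its height above the floor of the corridor, multiplied by the sign of its vertical velocity. This identifies $\Gamma_j$ with $\R/2h_j\Z$. It is a closed curve transverse to the flow, of length less than $1$.

We use the same coordinate for outgoing states. The time reversal of the incoming state $y$ is the outgoing state $-y$. Along the corridor $y$ increases by $\tan\theta$ times the horizontal distance covered. So a particle which enters at $y$ leaves at $y+c_j+y_j$, where $y_j$ depends only on $\eta$. The first return map $T^\omega$ to $\bigcup_j\Gamma_j$ preserves length and satisfies
\begin{equation}\label{return}
T^\omega(j,y)=T^\eta(j,y+c_j).
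\end{equation}

Call a point of $\Gamma_j$ singular if its orbit hits a singular corner before returning, and let $n_j$ be the number of such points. Let $\ell_j$ be the supremum of $|z_k-z_j|$ over the slots $k$ joined to $j$ by one step of $T^\omega$ or of its inverse. By \eqref{return}, $\ell_j$ depends only on $\eta$. The following facts are proved in the appendix.

\begin{proposition}\label{struct}
Assume \emph{(H)}. The following hold, the first three almost surely.
\begin{enumerate}
\item Almost every orbit in $X^\omega$ meets $\bigcup_j\Gamma_j$ at arbitrarily large positive and negative times.
\item The map $T^\omega$ is defined, and is locally a translation, at every nonsingular point of $\bigcup_j\Gamma_j$.
\item For every point of $X^\omega$ other than a singular corner, the forward or the backward orbit meets $\bigcup_j\Gamma_j$.
\item $\E\sum_{z_j\in[0,1)^2}(n_j+\ell_j^2)<\infty$.
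\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\nu$ be the Palm measure of the anchors, which is finite. Let $M$ be the set of pairs $(\omega,y)$, where $\omega$ has an anchor at the origin and $y$ is on the corresponding circle. Let $T$ be $T^\omega$ followed by the translation which brings the new anchor to the origin. By Proposition \ref{struct} and mass transport, $T$ is invertible and preserves $d\nu\,dy$, and the number of singular points is integrable.

Let $g_s$ add $s$ to every $c_j$. It preserves $\nu$ by \eqref{iid}. Equation \eqref{return} gives \eqref{shear} with $w=1$. So Proposition \ref{crit} applies with $M'=M$.

Let $f$ be a bounded $\Phi_t$-invariant function on $\Omega_\infty$. We may assume that it is constant along every orbit. It then defines a $T$-invariant function on $M$. Hence, almost surely, $\zeta\mapsto f(\omega_\zeta)$ is almost everywhere constant on each $\Gamma_j$. By Proposition \ref{struct}(3) it is almost everywhere constant near each regular point of $X^\omega$, and so on all of this connected surface. The constant is a translation invariant function of $\omega$, so it is not random.

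Thus $\Phi_t$ is ergodic on $\Omega_\infty$, and $\sigma_f(\{0\})=0$ for every $f\in L^2(\Omega_\infty)$ of mean zero. By Proposition \ref{slow}(1), $\sigma_f$ is absolutely continuous. Mixing follows from the Riemann--Lebesgue lemma.
\end{proof}

\subsection{Many particles in one forest}
We first need recurrence. The random rotation in a slot can send an orbit back along another one, and we show that this happens often enough.

\begin{proposition}\label{rec}
Assume \emph{(H)}. Almost surely, almost every orbit in $X^\omega$ returns to some bounded set at arbitrarily large times.
\end{proposition}

\begin{proof}
Condition on $\eta$ and choose a slot, which we number $0$. Number the others $1,2,\dots$ in order of increasing $r_j=|z_j-z_0|$. Let $q$ be the measure of the set of outgoing states on the mouth of slot $0$ whose orbit never comes back to $\Gamma_0$. By Proposition \ref{struct}(1) it is enough to show that $q=0$ almost surely.

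For $n\ge1$, follow the orbits leaving slot $0$, and stop them when they reach $\Gamma_0$ or some $\Gamma_j$ with $j\ge n$. Almost all of them are stopped, by Poincar\'e recurrence. Let $A_j^n\subset\Gamma_j$ be the set of stopping points, for $j\ge n$, and put $q_n=\sum_{j\ge n}|A_j^n|$. These sets depend only on $\eta$ and $c_1,\dots,c_{n-1}$. We have $A_j^n\subset A_j^j$ and $q\le q_{n+1}\le q_n\le1$. Put $\alpha_j=|A_j^j|$.

An orbit which arrives at $y\in A_n^n$ leaves slot $n$ at $y+c_n+y_n$. Suppose that this point is in $-A_n^n$. Then the orbit retraces another one which came from slot $0$, and returns to $\Gamma_0$ through slots of index less than $n$. So
$$q_n-q_{n+1}\ge\big|\{y\in A_n^n:\ y+c_n+y_n\in-A_n^n\}\big| .$$
By \eqref{iid}, the average of the right side over $c_n$ is $\alpha_n^2/2h_n\ge\alpha_n^2$. Summing over $n$ we get $\E\sum_n\alpha_n^2\le1$.

Given $r>0$, let $n$ be the first index with $r_n>r$. An orbit stopped on $\Gamma_j$ with $j\ge n$ comes directly from a slot of index less than $n$, so $r_j-\ell_j\le r$. Hence
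$$q\le\sum_j\alpha_j\,1_{[r_j-\ell_j,\,r_j]}(r).$$
Integrate this against the infinite measure $dr/(r\log r)$ on $[3,\infty)$, and let $\beta_j$ be the mass of $[r_j-\ell_j,r_j]$. If $q>0$ we obtain $\sum_j\alpha_j\beta_j=\infty$.

On the other hand, by Proposition \ref{struct}(4) and stationarity, almost surely $\ell_j\le r_j/2$ for all but finitely many $j$, and
$$\sum_{r_j\ge3}\frac{\ell_j^2}{(r_j\log r_j)^2}<\infty .$$
So $\sum_j\beta_j^2<\infty$, and $\sum_j\alpha_j\beta_j<\infty$ by the Cauchy--Schwarz inequality. Thus $q=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cloud}]
Since $f$ is bounded, we may assume that $|\rho|\le1$ and that $\rho$ is supported in $Q_R\times[\theta]$. Let $Z=X^\omega\cap(Q_R\times[\theta])$.

By Proposition \ref{rec}, the sums of the positive integrable function $e^{-|z|}$ along almost every orbit of $\phi_1$ diverge. So $\phi_1$ is conservative \cite[\S1.1]{Aa}. Let $s_1(\zeta)<s_2(\zeta)<\cdots$ be the times at which $\zeta\in Z$ returns to $Z$ under $\phi_1$. Each map $\zeta\mapsto\phi_{s_k(\zeta)}\zeta$ preserves the area on $Z$.

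Fix $\omega$, $t\ge0$ and $S>0$. Let $\|\cdot\|_{t,S}$ and $\langle\cdot,\cdot\rangle$ refer to $L^2([t,t+S],dr/S)$, and put $f_\zeta(r)=f(\Phi_r\omega_\zeta)$. For every unit vector $e$ and every $N$,
$$|\langle F,e\rangle|\le\int_Z|\langle f_\zeta,e\rangle|\,d\zeta=\int_Z\frac1N\sum_{k=1}^N|\langle f_\zeta(\cdot+s_k),e\rangle|\,d\zeta .$$
For any vectors $u_k$, the sum $\sum_k\langle u_k,e\rangle^2$ is at most the norm of their Gram matrix, and so at most its Hilbert--Schmidt norm. Therefore
\begin{equation}\label{gram}
\|F\|_{t,S}\le\int_Z\Big(\frac1{N^2}\sum_{k,l=1}^N\big\langle f_\zeta(\cdot+s_k),f_\zeta(\cdot+s_l)\big\rangle^2\Big)^{1/4}d\zeta .
\end{equation}

Let $S\to\infty$. For fixed integers $s,s'$, the ergodic theorem gives
$$\langle f_\zeta(\cdot+s),f_\zeta(\cdot+s')\rangle\to\hat\sigma_f(s-s').$$
For $t=0$ the convergence holds for almost every $(\omega,\zeta)$. By invariance of $m$, it also holds in measure, uniformly in $t$. The times $s_k$ take countably many values and do not depend on $t$ or $S$. So both statements remain true with $s=s_k(\zeta)$ and $s'=s_l(\zeta)$.

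Now $|s_k-s_l|\ge|k-l|$, and $\gamma(n)=\sup_{|s|\ge n}|\hat\sigma_f(s)|$ tends to zero by Theorem \ref{main}. The limit of the integrand in \eqref{gram} is at most
$$\Big(\frac1{N^2}\sum_{k,l=1}^N\gamma(|k-l|)^2\Big)^{1/4},$$
which tends to zero as $N\to\infty$. By bounded convergence we conclude that $\|F\|_{0,S}\to0$ almost surely, simultaneously for all our $\rho$. This proves (2). We also conclude that
$$\sup_{t\ge0}\ \frac1S\int_t^{t+S}\E F_r^2\,dr\to0\qquad\text{as }S\to\infty .$$
By Proposition \ref{slow}(2), $\limsup_{t\to\infty}\E F_t^2$ is at most this supremum for every $S$. This proves (1).
\end{proof}

\subsection{Generalization to disjoint trees}

\begin{proof}[Proof of Theorem \ref{disjoint}]
The thinning commutes with translations and dilations, and has bounded range. So Section \ref{sdil} applies without change. It remains to prove ergodicity for almost every $\theta$.

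Extend each vertical side of a tree up and down until it meets another tree. The thinned forest has finite range of dependence, so the lengths of these cuts have exponential tails. They divide the table into rectangles, three for each tree. The mean number of rectangles per unit area is finite, and so is the mean sum of their heights.

A rectangle of width $w$ and height $h$ gives two circles of length $2h$, formed by the states which enter it from the left and from the right. We use the coordinate $y$ as before. Put $s=\tan\theta$. Crossing the rectangle adds $sw$ to $y$. The particle then enters another rectangle, or the same one after a reflection. This passage is a piecewise translation $P$ which does not depend on $s$, with at most four singular points on each circle. So the map from one circle to the next is $y\mapsto P(y+sw)$, and this formula makes sense for all $s\in\R$.

Let $\nu$ be the product of the Palm measure of the circles with Lebesgue measure $ds$. Let $T$ be the above map followed by recentering, and let the flow $g$ translate $s$. Then \eqref{shear} holds, and each set $M'=\{|s|\le n\}$ satisfies the hypotheses of Proposition \ref{crit}.

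Apply that proposition to the ergodic averages of a countable family of bounded functions which is dense in $L^2$ of the Palm space of circles. We find that, for almost every $s$, every invariant function is constant on almost every circle. The constants on adjacent circles agree, because $T$ maps an arc of one to the other. Since $X^\omega$ is connected, ergodicity follows as in the proof of Theorem \ref{main}.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Proposition \ref{struct}]
\emph{Step 1: almost surely no orbit joins two singular corners.}
Consider such an orbit segment. Let $L_1$ and $L_2$ be the total horizontal and vertical distances that it covers, so that $L_2=L_1\tan\theta$. We count a passage through a corner of angle $\pi/2$ as two reflections. Take a tree of side $a$ whose center has abscissa $x$. A reflection on one of its vertical sides contributes $\pm2x-a$ to $L_1$. An endpoint on it contributes $\pm x\pm a/2$. The same holds for $L_2$, with ordinates and horizontal sides.

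Each of the countably many itineraries thus imposes an affine relation on the centers. It has probability zero unless all their coordinates cancel. Suppose that they do. By parity both endpoints are on the same tree, say of side $a$. Since $L_1>0$, both endpoints contribute $+a/2$, and there is no reflection on a vertical side of this tree. Cancellation then puts the endpoints on its opposite vertical sides, so $L_1\ge a$. But $L_1$ equals $a$ minus the sizes of the trees hit on vertical sides. So no vertical side is hit, and in the same way no horizontal side is hit. The segment is then a diagonal of the tree, which is absurd.

\smallskip
\emph{Step 2: almost surely every infinite half-orbit in $X^\omega$ is unbounded.}
Suppose that one is bounded. Enclose it, at a positive distance, in a reflecting frame $[-R_1,R_1]\times[-R_2,R_2]$. Take the frame so large that the component of the resulting table which contains the orbit has a singular corner. This component touches the frame, since $\B^\omega$ is unbounded.

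An orbit which joins two singular corners of the component must hit the frame, by Step 1. It then imposes a nontrivial affine relation on $(R_1,R_2)$. So for almost every frame there is no such orbit. On a compact connected translation surface which has a singular point and no saddle connection in the direction of the flow, every infinite half-orbit is dense \cite{ZeKa}, \cite[\S1]{MaTa}. This is a contradiction.

\smallskip
\emph{Step 3: orbits find slots quickly.}
Fix an initial direction. Add to the forest either nothing, or one tree of side at most $b$ with a corner at the origin. We claim that the orbit of the origin reaches $\partial Q_R$ before crossing a mouth with probability at most $Ce^{-R/C}$. In this step we allow the slots of any component of the table.

Let $\mathcal F_R$ be generated by the trees which meet $Q_R$. Let $N_R\in\mathcal F_R$ be the event that the orbit reaches $\partial Q_R$ without having crossed the mouth of a slot contained in the interior of $Q_R$. These events decrease with $R$. It suffices to find constants $L,\delta>0$ such that $\P(N_{R+L}\mid\mathcal F_R)\le1-\delta$ on $N_R$.

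Let $z$ be the first point of the orbit on $\partial Q_R$, and suppose that it is on the right side. The other sides are treated in the same way. Continue the orbit among the trees which meet $Q_R$, ignoring all others. None of these trees has its left side to the right of $z$, so the orbit keeps moving to the right. Unless it stops at a corner, after a bounded time it crosses the line $x=R+b$, and it then follows a ray.

Consider the trees which meet $z+Q_L$ and miss $Q_R$. If the orbit stops, ask that there be none. Otherwise ask that there be exactly five, that they form a slot lying in the interior of $z+Q_L$ and beyond the line $x=R+b+1$, and that the ray enter its corridor. Slots may open to the left or to the right, and $p>0$ near $1$. So for a large constant $L$ this event has conditional probability at least some $\delta>0$. It excludes $N_{R+L}$, which proves the claim.

By Steps 2 and 3 and Fubini's theorem, almost every orbit in $X^\omega$ crosses a mouth, both in the future and in the past. Since the flow preserves area, this gives (1).

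\smallskip
\emph{Step 4: beams.}
Three orbits leave each singular corner $\kappa$ of $\B^\omega$, and their reversals are the orbits which arrive there. By Steps 1 and 2 they are unbounded. Let $R_\kappa$ be the largest distance from $\kappa$ that one of them reaches before crossing a mouth. Step 3 and the Mecke formula give
\begin{equation}\label{mom}
\E\sum_{\kappa\in[0,1)^2}(1+R_\kappa)^2<\infty .
\end{equation}
Each orbit arriving at a singular corner accounts for at most one singular point on $\bigcup_j\Gamma_j$. By mass transport we get the bound on $n_j$ in (4). In particular each $n_j$ is finite.

The points of $\Gamma_j$ at which $T^\omega$ is defined form an open set, which has full measure by (1). On each component of this set the return time is constant and $T^\omega$ is a translation. An endpoint of a component is singular, since otherwise its orbit would return too. This proves (2).

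Each $\Gamma_j$ has a singular point. Otherwise $T^\omega$ would map it onto a circle of the same length. The $h_j$ are almost surely distinct, so this circle would be $\Gamma_j$, and its orbits would be bounded.

Call \emph{beam} the closure of the strip swept out by a component until its return. Each of the two sides of a beam is a limit of orbit segments. It contains a singular corner $\kappa$, and only one by Step 1. So it consists of an orbit going from a circle to $\kappa$, followed by an orbit going from $\kappa$ to the next circle. The beam is therefore within distance $R_\kappa+C$ of $\kappa$. Each $\kappa$ is on a side of at most six beams. Mass transport and \eqref{mom} now give the bound on $\ell_j$ in (4).

By \eqref{mom} again, almost surely every bounded set meets only finitely many beams. So the union of the beams is closed. It has full measure by (1), and hence it is all of $X^\omega$. Every point of a beam, other than a singular corner, is joined by its forward or backward orbit to one of the two ends of the beam. This proves (3).
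\end{proof}

\end{document}
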